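\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\RN}{{\mathbb R}^N_+}
\newcommand{\eps}{\varepsilon}
\newcommand{\uv}{\underline v}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Monotonicity and symmetry in half-spaces]{Monotonicity and symmetry in half-spaces of positive solutions to $-\Delta_p u=f(u)$ when $f$ changes sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study positive solutions of $-\Delta_pu=f(u)$ in a half-space that have bounded gradient and vanish on the boundary. The main case is the degenerate one, $p>2$, with a nonlinearity that changes sign. Under a condition on $f$ at the origin, we prove in every dimension that a solution is monotone and one-dimensional, unless it exceeds a level at which a one-dimensional solution develops a flat core. This exception cannot be removed. We deduce a necessary and sufficient condition on $f$ for the Liouville property. The nonlinearity need not be Lipschitz continuous, and for $1<p\le2$ continuity is enough.
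\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Dirichlet problem
\begin{equation}\label{P}
\begin{cases}
-\Delta_p u=f(u) & \text{in }\RN,\\
u>0 & \text{in }\RN,\\
u=0 & \text{on }\partial\RN,
\end{cases}
\end{equation}
for $N\ge2$ and $1<p<\infty$, under the following hypotheses:

\begin{itemize}
\item[$(h_1)$] $f$ is continuous in $[0,\infty)$. If $p>2$, then $f\in C^{0,\gamma}_{loc}((0,\infty))$ for some $\gamma>1-\frac2p$.
\item[$(h_2)$] The limit
\[
f_0=\lim_{t\to0^+}\frac{f(t)}{t^{p-1}}
\]
exists in $(-\infty,+\infty]$. If $p<2$, then $f_0\ge0$.
\end{itemize}

\noindent No sign is imposed on $f$, and every locally Lipschitz function satisfies $(h_1)$. Points are written $x=(x',y)\in\R^{N-1}\times\R$, so that $\RN=\{y>0\}$. Solutions are weak solutions of class $C^{1,\alpha}_{loc}(\overline{\RN})$. By $(h_2)$ and the strong maximum principle \cite{V}, a nonnegative solution is either positive or identically zero. Bounded solutions have bounded gradient. We ask two questions: \emph{is $u$ monotone in $y$, and does it depend on $y$ alone?}\\

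For $p=2$ and $f$ Lipschitz with $f(0)\ge0$, monotonicity follows from the moving plane method \cite{Dan,BCN2}. Berestycki, Caffarelli and Nirenberg proved that a bounded solution is one-dimensional if $f(\sup u)\le0$ \cite{BCN1}, and conjectured that every bounded solution satisfies $f(\sup u)=0$ \cite{BCN2}. For results in low dimension see \cite{BCN2,FV,BF}. For nonexistence in all dimensions, when $f\ge0$ is convex or $f(t)/t$ is nondecreasing, see \cite{CLZ,DSS,LS}.\\

For $p\ne2$ the moving plane method relies on the comparison principles of Damascelli and Sciunzi \cite{DS1,DS2}, which apply across the critical set of $u$ only where $f(u)\neq0$. For positive locally Lipschitz $f$, monotonicity was obtained in \cite{FMS1,FMRS} when $p<2$, and in \cite{FMS2} for power-like $f$ when $2<p<3$. Farina, Montoro and Sciunzi \cite{FMS} then reached all $p>2$, for positive $f$ with $f_0$ finite. Nonlinearities that change sign in the range of $u$ were treated by Esposito, Farina, Montoro and Sciunzi \cite{EFMS} for $\frac{2N+2}{N+2}<p<2$, a range recently enlarged to $\frac32<p<2$ by Le \cite{Le2}. One-dimensional symmetry under further assumptions on $f$ or $u$ is studied in \cite{DG,FMS1,Le1}. We know of no general monotonicity theorem for $p>2$ when $f$ changes sign in the range of $u$.\\

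That case has a genuine obstruction, because solutions may be constant on open sets. To describe it, let $F(t)=\int_0^tf$ and $p'=\frac p{p-1}$. For $c>0$ put
\[
t_c=\inf\{t>0:F(t)=c\},\qquad H_c(t)=\int_0^t\frac{ds}{[p'(c-F(s))]^{1/p}},\qquad y_c=H_c(t_c),
\]
where $t_c$ and $y_c$ may be infinite. Let $U_c=H_c^{-1}$ on $[0,y_c)$ and $U_c=t_c$ on $[y_c,\infty)$. On $[0,y_c)$ the function $U_c(y)$ solves the equation, with $U_c'>0$ and $\frac1{p'}(U_c')^p+F(U_c)=c$. We call $z>0$ a \emph{flat level} if
\begin{equation}\label{flat}
f(z)=0,\qquad F<F(z)\ \text{ in }[0,z),\qquad \int_0^z\frac{dt}{(F(z)-F(t))^{1/p}}<\infty .
\end{equation}
In that case $U_{F(z)}$ is a solution of \eqref{P} that equals $z$ from some height on. Our main result says that flat levels are the only obstruction, both to monotonicity and to symmetry.

\begin{theorem}\label{main}
Assume $(h_1)$, $(h_2)$, and let $u$ be a solution of \eqref{P} with $|\nabla u|\in L^\infty(\RN)$. Then at least one of the following holds:
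\begin{itemize}
\item[(a)] $u=U_c(y)$ for some $c>0$, and $\partial_yu>0$ in $\overline{\RN}$;
\item[(b)] $u\ge U_{F(z)}(y)$ for some flat level $z$.
\end{itemize}
If there is no flat level in $(0,\sup u)$, then $u=U_c(y)$ for some $c>0$. In that case $\partial_yu>0$ in $\{u<\sup u\}$, and $f(\sup u)=0$ if $u$ is bounded.
\end{theorem}

A one-sided condition at the zeros of $f$ rules out flat levels.

\begin{corollary}\label{cor}
Assume $(h_1)$, $(h_2)$ and
\[
\limsup_{t\to z^-}\frac{f(t)}{(z-t)^{p-1}}<+\infty\qquad\text{at every zero $z>0$ of $f$}.
\]
Then every solution of \eqref{P} with bounded gradient depends only on $y$ and satisfies $\partial_yu>0$.
\end{corollary}

Corollary \ref{cor} contains Theorems 1.1 and 1.2 of \cite{FMS} and adds symmetry to their conclusions. For $p\le2$, Theorem \ref{main} covers merely continuous nonlinearities, to which the usual moving plane argument does not apply even for the Laplacian.

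The alternative in Theorem \ref{main} also tells exactly when \eqref{P} is solvable. No assumption on flat levels is needed for this.

\begin{theorem}\label{liou}
Assume $(h_1)$, $(h_2)$. Problem \eqref{P} has a bounded solution if and only if
\begin{equation}\label{record}
\text{there is $z>0$ such that $f(z)=0$ and $F<F(z)$ in $[0,z)$.}
\end{equation}
It has a solution with bounded gradient if and only if \eqref{record} holds or $F$ is bounded.
\end{theorem}

For instance, if $p\ge2$ and $q>p-1$, there is no solution with bounded gradient for $f(u)=u^q-u^{p-1}$, in any dimension. The same is true for $f(u)=u^q$, without the upper bound on $q$ required in \cite[Theorem 1.3]{FMS}.

The last result shows that the exception in Theorem \ref{main} is needed. For nonlinearities with simple zeros it describes exactly when monotonicity fails.

\begin{theorem}\label{sharp}
Let $p>2$ and assume $(h_1)$, $(h_2)$.
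\begin{itemize}
\item[(i)] If $z$ is a flat level, then $f$ can be replaced in $[z,\infty)$ by a locally Lipschitz function vanishing at $z$, in such a way that \eqref{P} has a bounded solution which is neither monotone nor one-dimensional.
\item[(ii)] Let $f\in C^1((0,\infty))$ have only simple zeros in $(0,\infty)$. If some bounded solution exceeds a flat level, then there is a bounded one-dimensional solution which is not monotone. Hence all bounded solutions are monotone and one-dimensional if and only if all bounded one-dimensional solutions are monotone.
\end{itemize}
\end{theorem}

We do not classify the solutions that exceed a flat level, and we do not treat $f_0=-\infty$.\\

The proof of Theorem \ref{main} replaces the moving plane method by a counting argument. The envelope $\min\{u(x',s):y\le s\le2\lambda-y\}$ is a monotone supersolution, and the defect in its Rellich identity is a nonnegative measure $\D_\lambda$. The mass of $\D_\lambda$ in a cylinder is bounded by a lateral flux, which is carried only by the vertical lines on which $u$ is not monotone. We first classify the bounded solutions for which every $\D_\lambda$ vanishes. By compactness it follows that, unless (b) holds, each unit column in which monotonicity fails has a definite amount of mass nearby. Comparing mass and flux gains a factor $1/R$ in the number of such columns within distance $R$. After $N$ steps none is left. Unbounded solutions are treated separately, by barriers.

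Several ideas come from earlier work. Brock \cite{Br} obtained local symmetry from an energy identity instead of a comparison principle, and $\D_\lambda$ was suggested by his continuous Steiner symmetrization. Quotients of solutions of the linearized equation are used in \cite{BCN2}, and the sliding of radial subsolutions in \cite{CS,BCN1}. Iterations that defeat polynomial growth appear in \cite{FMS1,LS}. The rescaling in regions where $u$ is small is that of \cite{FMS}.\\

Section \ref{pre} collects the known results that we use and some facts about noncritical points. Section \ref{proofs} contains the proof of Theorem \ref{main}, followed by those of the other statements.

\section{Preliminaries}\label{pre}

The letter $C$ stands for positive constants whose value may change. Balls of $\R^{N-1}$ are denoted by $B'_R$, and primes on differential operators refer to the variable $x'$. We set
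\[
\Sigma_\lambda=\R^{N-1}\times(0,\lambda),\qquad \Sigma_\infty=\RN,\qquad v_\lambda(x',y)=v(x',2\lambda-y).
\]
We write $a(\xi)=|\xi|^{p-2}\xi$ and $A(\xi)=Da(\xi)$. The matrix $A(\xi)$ is symmetric, with eigenvalues comparable to $|\xi|^{p-2}$. A \emph{local solution} is a $C^1$ weak solution of $-\Delta_pv=f(v)$ in an open set. A point is \emph{regular} for $v$ if $\nabla v\ne0$ there.

\begin{theorem}[\cite{V}]\label{hopf}
Let $v\ge0$ be of class $C^1$ and satisfy $\Delta_pv\le Kv^{p-1}$ weakly in a domain. Then $v\equiv0$ or $v>0$. In the second case, if $v$ is $C^1$ up to a boundary point $x_0$ with an interior tangent ball and $v(x_0)=0$, then $\nabla v(x_0)\ne0$.
\end{theorem}

By $(h_2)$, solutions of \eqref{P} therefore satisfy $\partial_yu>0$ on $\{y=0\}$. We need one more consequence. Let $v$ be a local solution near $x_0$, with $\nabla v(x_0)=0$ and $v(x_0)=t$, and let $B$ be a ball with $x_0\in\overline B$. Then
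\begin{equation}\label{H}
v\ge t\text{ in }B\ \Longrightarrow\ f(t)\le0,\qquad\qquad v\le t\text{ in }B\ \Longrightarrow\ f(t)\ge0 .
\end{equation}
Otherwise $|v-t|$ would be $p$-superharmonic and not identically zero in a small ball having $x_0$ on its boundary.

\begin{theorem}\label{reg}
Assume $(h_1)$.
\begin{itemize}
\item[(i)] Locally Lipschitz weak solutions of the equation are $C^{1,\alpha}_{loc}$. A solution of \eqref{P} with bounded gradient has finite $C^{1,\alpha}$ norm in each strip $\Sigma_\lambda$, $\lambda<\infty$. A bounded solution has finite $C^{1,\alpha}$ norm in $\RN$.
\item[(ii)] If $v$ solves \eqref{P}, then $|\nabla v|^{\frac{p-2}2}\nabla v\in W^{1,2}_{loc}(\RN)$.
\end{itemize}
\end{theorem}

For (i) see \cite{Di,T}, applied near the boundary to the odd extension. For $p>2$, (ii) is \cite[Theorem 1.1]{BS}, which asks for a right-hand side in $W^{s,p'}_{loc}$ with $s>1-\frac2p$. This is our only use of H\"older continuity. For $p\le2$, (ii) follows from $a(\nabla v)\in W^{1,2}_{loc}$, which holds for right-hand sides in $L^2_{loc}$ \cite{CM}. By (i), any sequence of horizontal translates of a solution with bounded gradient has a subsequence converging in $C^1_{loc}(\overline{\RN})$ to a nonnegative solution.

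The following facts are needed only where the solution is small.

\begin{theorem}\label{small}
\begin{itemize}
\item[(i)] For $K>0$, the positive functions $w\in C^1(\overline{\RN})$ with $|\Delta_pw|\le Kw^{p-1}$, $w=0$ on $\{y=0\}$ and $w(0,1)=1$ form a compact subset of $C^1_{loc}(\overline{\RN})$.
\item[(ii)] If such a function is $p$-harmonic, then $w=y$.
\item[(iii)] Let $p\ge2$, $k>0$, and let $w,\tilde w$ be positive $C^1$ solutions of $\Delta_pw=kw^{p-1}$ in a domain. If $w\le\tilde w$, then $w<\tilde w$ or $w\equiv\tilde w$. If $\partial_yw\ge0$, then $\partial_yw>0$ or $\partial_yw\equiv0$.
\end{itemize}
\end{theorem}

Part (i) is derived from the interior and boundary Harnack inequalities in the proof of \cite[Theorem 3.1]{FMS}. Part (ii) is due to \cite{KSZ}. Part (iii) is the local form of \cite[Theorems 1.2 and 1.4]{DS2}; see also \cite{EFMS}. Those results are stated for positive nonlinearities, and here they are applied locally to $C-w$ and $C-\tilde w$.\\

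Near regular points we use the partial hodograph transform, which turns $f$ into a right-hand side. If $\partial_yv>0$, define $h$ by $v(x',h(x',t))=t$, so that $\nabla v=(-\nabla'h,1)/h_t$. The function
\[
\mathcal E(q,s)=\tfrac1p(1+|q|^2)^{p/2}s^{1-p},\qquad q\in\R^{N-1},\ s>0,
\]
is smooth and has positive definite Hessian. At corresponding points,
\begin{equation}\label{hodo}
-\Delta_pv=\dv_{x',t}D\mathcal E(\nabla'h,h_t)
=\dv'\Big(|\nabla v|^{p-1}\frac{\nabla'h}{\sqrt{1+|\nabla'h|^2}}\Big)-\partial_t\frac{|\nabla v|^p}{p'} .
\end{equation}
To check this, note that $D\mathcal E=-(a_1,\dots,a_{N-1},|\nabla v|^p/p')$ with $a=a(\nabla v)$. The derivatives in the variables $(x',t)$ are $\partial_i-\frac{\partial_iv}{\partial_yv}\partial_y$ and $\frac1{\partial_yv}\partial_y$, and $\partial_y(|\nabla v|^p/p')=\nabla v\cdot\partial_ya$.

A \emph{Killing field} is a vector field $X(x)=Bx+b$ with $B$ antisymmetric. We write $Xv=X\cdot\nabla v$.

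\begin{lemma}\label{regular}
Let $f$ be continuous, let $v$ be a local solution and let $x_0$ be a regular point.
\begin{itemize}
\item[(i)] $v$ is $C^2$ near $x_0$.
\item[(ii)] If $X,Y$ are Killing fields, then $\dv\big((Yv)^2A(\nabla v)\nabla\frac{Xv}{Yv}\big)=0$ weakly in $\{Yv\ne0\}$.
\item[(iii)] Let $w=\partial_yv$, or let $w=\tilde v-v$ for another local solution $\tilde v$, and let $w(x_0)=0$. Suppose that $w$ does not change sign near $x_0$, or that $w$ vanishes in an open set whose closure contains $x_0$. Then $w\equiv0$ near $x_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take the hodograph transform in the direction of $\nabla v(x_0)$. The equation is uniformly elliptic near $x_0$, so $v$ and $h$ belong to $W^{2,2}\cap C^{1,\alpha}$, and $\dv D\mathcal E(Dh)=f(t)$. For $i<N$ we get $\dv(D^2\mathcal E(Dh)D\partial_ih)=0$. The coefficients are H\"older continuous, hence $\partial_ih\in C^{1,\alpha}$. The equation then shows that $h_{tt}$ is continuous.

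(ii) Composing $v$ with the flow of $X$ gives a family of solutions. Differentiating the weak formulation, we obtain
\[
\int A(\nabla v)\nabla(Xv)\cdot\nabla\varphi=-\int f(v)\,X\varphi
\]
for $\varphi\in C^1_c(\{\nabla v\ne0\})$. Take $\varphi=\psi\,Yv$ with $\psi$ smooth, and subtract the identity with $X$ and $Y$ exchanged:
\begin{multline*}
\int A(\nabla v)\big(Yv\,\nabla Xv-Xv\,\nabla Yv\big)\cdot\nabla\psi\\
=-\int\Big(\psi\,[X,Y]F(v)+YF(v)\,X\psi-XF(v)\,Y\psi\Big).
\end{multline*}
Killing fields have zero divergence, so the last integral vanishes after an integration by parts.

(iii) In the first case apply (ii) with $X=e_N$ and the constant field $Y=\nabla v(x_0)$. In the second case $\nabla\tilde v(x_0)=\nabla v(x_0)$, and we subtract the equations of the two hodograph transforms, so that $f(t)$ cancels. Thus $\partial_yv/Yv$, respectively $h-\tilde h$, solves a uniformly elliptic equation $\dv(B\nabla\,\cdot)=0$ with a symmetric $C^1$ matrix $B$. The strong maximum principle and unique continuation \cite{GL} hold for such equations, and they give the conclusion.
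\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofs}

Hypotheses $(h_1)$ and $(h_2)$ are in force from now on. We shall often arrive at a solution $u$ such that, for some $c>0$,
\begin{equation}\label{star}
u\ge U_c\ \text{ in }\RN,\qquad u=U_c\ \text{ in }\Sigma_{y_c}.
\end{equation}
If $y_c=\infty$, this is alternative (a). If $y_c<\infty$, then $t_c$ is finite, $\nabla u=0$ on $\{y=y_c\}$, and $u\ge t_c$ above this hyperplane. So $f(t_c)\le0$ by \eqref{H}, while $f(t_c)\ge0$ by the definition of $t_c$. Hence \emph{$t_c$ is a flat level}, and (b) holds.

We also note that $H_{c'}(t)\to H_c(t)$ as $c'\to c$, for every $t<t_c$. Therefore
\begin{equation}\label{down}
v\le U_{c'}\ \text{ for all }c'>c\quad\Longrightarrow\quad v\le U_c\ \text{ in }\Sigma_{y_c}.
\end{equation}

The first three lemmas compare solutions with one-dimensional profiles.

\begin{lemma}\label{lower}
Let $u$ solve \eqref{P}.
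\begin{itemize}
\item[(i)] Let $0<m\le\infty$, and suppose that $\{u>t\}$ contains arbitrarily large balls for every $t<m$. Then $u\ge U_c$ for every real $c$ with $0<c\le\sup_{[0,m)}F$.
\item[(ii)] If $f_0>0$, then $\inf_{x'}u(x',1)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a radial function $\Phi\in C^1(\overline{B_R})$ a \emph{cap} if, for some $0<r<R$:
\begin{itemize}
\item $\Phi=0$ on $\partial B_R$, and $\Phi\equiv\tau>0$ in $\overline{B_r}$, with $f(\tau)>0$;
\item in $B_R\setminus\overline{B_r}$ the function $\Phi$ is $C^2$, $\nabla\Phi\ne0$ and $-\Delta_p\Phi<f(\Phi)$.
\end{itemize}
A translate of a cap, whose closed ball lies in $\RN$, cannot touch $u$ from below. Indeed, contact on $\partial B_R$ is excluded by $u>0$, and contact in $\overline{B_r}$ by \eqref{H}. At a contact point in the annulus both functions are $C^2$, and the strict inequality gives a contradiction. By connectedness, if one such translate lies strictly below $u$, then all of them do.

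(i) Suppose first that $c<\sup_{[0,m)}F$ is a regular value of $F$. Then $t_c<m$ and $f(t_c)>0$. For small $\eps>0$ we have $c-F(t)\ge2\eps(t_c-t)$ in $[0,t_c]$. The increasing solution of
\[
\tfrac1{p'}(\phi')^p=c-F(\phi)-\eps(t_c-\phi),\qquad\phi(0)=0,
\]
satisfies $-((\phi')^{p-1})'=f(\phi)-\eps$ and reaches $t_c$ at a finite point with zero slope. Extend it by $t_c$, and set $\Phi(x)=\phi(R-|x|)$. Where $0<\Phi<t_c$ we have
\[
-\Delta_p\Phi=f(\Phi)-\eps+\frac{N-1}{|x|}(\phi')^{p-1},
\]
so $\Phi$ is a cap for large $R$. By assumption one translate lies strictly below $u$. Hence all do, and $u(x',y)\ge\phi(y)$. Letting $\eps\to0$ we find
\[
u(x',y)\ge t\qquad\text{whenever }t<t_c\text{ and }y>H_c(t).
\]
By Sard's lemma, any $c$ in the statement is an increasing limit of regular values. The last property passes to the limit, and it means that $u\ge U_c$.

(ii) Let $0<k<f_0$. The construction above gives a cap $\Phi$, with $R>1$, for the nonlinearity $kt^{p-1}$. For small $\delta>0$ the function $\delta\Phi$ is a cap for $f$, and one of its translates lies strictly below $u$. Hence all do.
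\end{proof}

\begin{lemma}\label{upper}
Let $v$ have finite $C^{1,\alpha}$ norm in $\RN$, with $0\le v\le m<\infty$ and $v=0$ on $\{y=0\}$. Suppose that $v$ is a local solution in $\{\nabla v\ne0\}$. Then $v\le U_c$ for every $c>\max_{[0,m]}F$.
\end{lemma}

\begin{proof}
Suppose that $s=\sup(H_c(v)-y)$ is positive. Along a maximizing sequence, $y$ stays in a compact subset of $(0,\infty)$. So a limit $\tilde v$ of horizontal translates of $v$ satisfies $H_c(\tilde v)\le y+s$, with equality at some point of $\RN$. The function $\tilde v$ is again a local solution in its regular set. At each point of equality it touches $U_c(y+s)$, whose gradient is not zero. By Lemma \ref{regular}(iii) the set of these points is open, hence it is all of $\RN$. This is impossible, since $H_c(\tilde v)$ is bounded.
\end{proof}

\begin{lemma}\label{Fbound}
Let $u$ solve \eqref{P}, with $|\nabla u|\le L$ and $M=\sup u$. If $M<\infty$, then $F\le F(M)$ in $[0,M]$. If $M=\infty$, then $F\ge-L^p/p'$ in $[0,\infty)$.
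\end{lemma}

\begin{proof}
Suppose not. Then there are $0<t_0<t_1$ such that $t_0<M$, $f(t_0)<0$, $F<F(t_0)$ in $(t_0,t_1]$, and
\begin{equation}\label{either}
t_1>M\qquad\text{or}\qquad F(t_0)-F(t_1)>L^p/p'.
\end{equation}
Indeed, take $t_1$ slightly larger than $M$ in the first case, and such that $F(t_1)<-L^p/p'$ in the second. Then let $t_0$ be the last point before $t_1$ at which $F$ takes a suitable regular value.

Let $\phi\in C^1(\R)$ be equal to $t_0$ in $(-\infty,0]$, then increase according to $\frac1{p'}(\phi')^p=F(t_0)-F(\phi)$ until it reaches $t_1$, and be affine afterwards. By \eqref{either}, $u\le\phi(y+s)$ for large $s$. Since $t_0<M$, there is a least such $s$. The difference $\phi(y+s)-u$ has infimum zero, is at least $t_0-Ly$, and tends to $+\infty$ uniformly as $y\to\infty$. So a limit $v$ of horizontal translates of $u$ touches $\phi(y+s)$ from below in $\RN$.

Contact at a value $\ge t_1$ is excluded by \eqref{either}, and contact at the value $t_0$ by \eqref{H}. Contact at a value in $(t_0,t_1)$ spreads, by Lemma \ref{regular}(iii), up to the value $t_1$. This is a contradiction.
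\end{proof}

We now introduce the main tool. For a bounded solution $v$ of \eqref{P} and $\lambda>0$, let
\[
V_\lambda(x',y)=\min_{y\le s\le2\lambda-y}v(x',s),\qquad(x',y)\in\Sigma_\lambda .
\]
For a nonnegative Lipschitz function $w$, consider the vector field
\[
S[w]=\partial_yw\;a(\nabla w)-\Big(\frac{|\nabla w|^p}{p}-F(w)\Big)e_N,
\]
and define the distribution
\[
\D_\lambda[v]=-\dv S[V_\lambda]\qquad\text{in }\Sigma_\lambda .
\]

\begin{lemma}\label{envelope}
Let $v$ be a bounded solution of \eqref{P}, with $|\nabla v|\le L$.
\begin{itemize}
\item[(i)] $\D_\lambda[v]$ is a nonnegative measure. If it vanishes, then $V_\lambda$ is a local solution in every ball where $\partial_yV_\lambda$ has a positive lower bound.
\item[(ii)] Let $E=\{x':v(x',\cdot)\text{ is not nondecreasing in }[0,2\lambda]\}$. For $0\le\eta\in C_c^\infty(\R^{N-1})$,
\begin{equation}\label{flux}
\int_{\Sigma_\lambda}\eta(x')\,d\D_\lambda[v]\le2\lambda L^p\int_E|\nabla\eta|\,dx' .
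\end{equation}
\item[(iii)] If $v_n$ are bounded solutions, $v_n\to v$ in $C^1_{loc}(\overline{\RN})$ and $\lambda_n\to\lambda$, then $\D_{\lambda_n}[v_n]\to\D_\lambda[v]$ in the sense of distributions in $\Sigma_\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $V=V_\lambda=\min_{|\theta|\le1}v(x',\lambda+\theta(\lambda-y))$. This function is Lipschitz continuous and nondecreasing in $y$. At a point where it is differentiable, its gradient is that of any function of the family that realizes the minimum. Moreover $\partial_yv=0$ at an interior minimum point. Hence, at such a point,
\begin{equation}\label{gradV}
\nabla V(x',y)=\big(\nabla'v(x',s),|\partial_yv(x',s)|\big)\quad\text{for every minimizing }s\in[y,2\lambda-y].
\end{equation}
Limits of minimizing points are minimizing. So in (iii) the gradients of the envelopes converge almost everywhere, and (iii) follows by dominated convergence.

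(i) We first show that $V$ is a weak supersolution. The minimum of two Lipschitz weak supersolutions $w_1,w_2$ is one as well. To see this, let $\varphi\geq0$ and $\vartheta=\min\{1,(w_2-w_1)^+/\eps\}$. Test the two inequalities with $\vartheta\varphi$ and $(1-\vartheta)\varphi$, and add them. The term $\varphi\,(a(\nabla w_1)-a(\nabla w_2))\cdot\nabla\vartheta$ is nonpositive and can be dropped. Then let $\eps\to0$.

Fix $y_0\in(0,\lambda)$. For $y$ close to $y_0$, $V$ is the minimum of the local solutions
\[
v(x',y+\tau),\qquad v(x',2\lambda-y-\tau),\qquad0\le\tau\le\tfrac32(\lambda-y_0).
\]
Take minima over an increasing sequence of finite sets of $\tau$ with dense union. These are supersolutions. They converge uniformly to $V$, and their gradients converge almost everywhere by the argument used for (iii). Thus $\nu=-\Delta_pV-f(V)$ is a nonnegative measure in $\Sigma_\lambda$.

Let $\delta_\eps w=(w(\cdot+\eps e_N)-w)/\eps$. For $\eps>0$ we have $\delta_\eps V\ge0$ and, by convexity, $a(\nabla V)\cdot\nabla\delta_\eps V\le\frac1p\delta_\eps|\nabla V|^p$. So, for $0\le\varphi\in C_c^\infty(\Sigma_\lambda)$,
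\[
\int\varphi\,\delta_\eps V\,d\nu\le\int\Big(\delta_\eps V\,a(\nabla V)\cdot\nabla\varphi+\frac\varphi p\,\delta_\eps|\nabla V|^p-f(V)\,\varphi\,\delta_\eps V\Big).
\]
In the middle term move the difference quotient onto $\varphi$, and let $\eps\to0$:
\begin{equation}\label{rellich}
0\le\limsup_{\eps\to0^+}\int\varphi\,\delta_\eps V\,d\nu\le\int S[V]\cdot\nabla\varphi=\langle\D_\lambda[v],\varphi\rangle .
\end{equation}
Together with Theorem \ref{reg}(i), this proves (i).

(ii) The same computation for $v$, with both signs of $\eps$, gives $\dv S[v]=0$. Let $\zeta_k(y)=\min\{1,(k\min\{y,\lambda-y\}-1)^+\}$. Then
\[
\int\eta\,\zeta_k\,d\D_\lambda[v]=\int\zeta_k\,(S[V]-S[v])\cdot\nabla\eta+\int\eta\,\zeta_k'\,(S_N[V]-S_N[v]).
\]
The last component $S_N[w]$ is even in $\partial_yw$. By \eqref{gradV}, $S_N[V](x',y)=S_N[v](x',s)$ for a minimizing $s$. Uniformly for $x'$ in the support of $\eta$, we have $s-y\to0$ as $y\to\lambda$, and also as $y\to0$, because $v>0$ in $\RN$. Since $S_N[v]$ is continuous, the last integral tends to zero as $k\to\infty$. Finally $V=v$ on the lines with $x'\notin E$, so $S[V]=S[v]$ almost everywhere on their union. This gives \eqref{flux}.
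\end{proof}

Next we examine the solutions for which all these measures vanish. For a bounded solution $v$, set
\[
\uv(x',y)=\inf_{s\ge y}v(x',s),\qquad O=\{\uv<v\},\qquad\mathcal R=\{x\in\RN:\nabla v(x)\ne0\}.
\]
The function $\uv$ is Lipschitz continuous and nondecreasing in $y$. The set $O$ is open and contains $\{\partial_yv<0\}$.

\begin{lemma}\label{structure}
Let $v$ be a bounded solution of \eqref{P} with $\D_\lambda[v]=0$ for all $\lambda>0$. Then $\mathcal R_+=\mathcal R\setminus O$ is a union of connected components of $\mathcal R$, including the one adjacent to $\{y=0\}$, and $\partial_yv>0$ in $\mathcal R_+$. Moreover $\uv$ has finite $C^{1,\alpha}$ norm in $\RN$, and $\nabla\uv=\chi_{\mathcal R_+}\nabla v$.
\end{lemma}

\begin{proof}
Call $x$ \emph{generic} if $v(x)$ is a regular value of $v(x',\cdot)$. By Sard's lemma in one variable, generic points are dense in $\{\partial_yv\ne0\}$. If $x\in O$ is generic, then $y$ is an endpoint of a component $(y_1,y_2)$ of $\{s:v(x',s)>v(x)\}$, with $0<y_1<y_2<\infty$. Let $\lambda(x)=(y_1+y_2)/2$. Note that $\lambda(x)-y$ has the sign of $\partial_yv(x)$.

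\smallskip
\emph{Step 1. Let $x\in O$ be generic, let $\lambda=\lambda(x)$, and let $\Omega$ be the component of $\mathcal R$ containing $x$. Then $\Omega\subset\Sigma_{2\lambda}$ and $v=v_\lambda$ in $\Omega$.}

We have $\partial_yv(x',y_1)>0>\partial_yv(x',y_2)$, and $v>v(x)$ between these two points. So near $(x',y_1)$ the envelope $V_\lambda$ equals $\min\{v,v_\lambda\}$, and $\partial_yV_\lambda$ has a positive lower bound. By Lemma \ref{envelope}(i), $V_\lambda$ is a local solution there. It touches both $v$ and $v_\lambda$ at $(x',y_1)$. By Lemma \ref{regular}(iii), $v=v_\lambda$ near $(x',y_1)$, and hence also near $(x',y_2)$.

Consider the set of points of $\Omega\cap\Sigma_{2\lambda}$ near which $v=v_\lambda$. It is open and nonempty. At a limit point in $\Omega$ we have $v_\lambda=v>0$, so this point lies in $\Sigma_{2\lambda}$, and it belongs to the set by Lemma \ref{regular}(iii). The set is therefore $\Omega$.

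\smallskip
\emph{Step 2. If $x,\tilde x$ lie in the same component of $\mathcal R$ and $\partial_yv(x)<0<\partial_yv(\tilde x)$, then $y>\tilde y$.}

Otherwise, after a small perturbation, both points are generic and $y<\tilde y$. Reflect them across the hyperplane at height $\lambda(x)<y$. By Step 1 the new points lie in a common component of $\mathcal R$, carry the same values of $v$, and are generic. Both the signs of $\partial_yv$ and the order of the heights are reversed. So we obtain a pair of the same kind, and each point has moved strictly down its vertical line. By iteration, $v(x',\cdot)$ takes the positive regular value $v(x)$ infinitely many times in $(0,y)$. This is impossible.

\smallskip
\emph{Step 3. The set $\mathcal R\cap\{\partial_yv\le0\}$ is contained in $O$, and so is every component $\Omega$ of $\mathcal R$ that meets $O$.}

The function $\partial_yv$ cannot vanish in an open subset of a component. If it did, it would vanish in the whole component, by Lemma \ref{regular}(iii). Then $v$ and $\nabla v$ would be constant on vertical segments of the component. These segments would extend down to $\{y=0\}$, contradicting $v>0$.

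Hence, by Lemma \ref{regular}(iii), $\partial_yv$ takes both signs near each of its zeros in $\mathcal R$. Let $x_0$ be such a zero. By Step 2, $\partial_yv\le0$ in the part of its component where $y>y_0$, and therefore $\partial_yv<0$ there. So $x_0\in O$, which proves the first assertion.

Now let $\Omega$ meet $O$, and let $G$ be a component of $\Omega\cap\{\partial_yv>0\}$. Either $G=\Omega$, or $G$ has a boundary point in $\Omega$, and this point belongs to $O$. In both cases $G$ contains a generic point $x\in O$. Let $\lambda=\lambda(x)>y$. By Step 1, $\partial_yv=0$ at the points of $\Omega$ of height $\lambda$, so $G\subset\Sigma_\lambda$. The reflection of any point of $G$ lies above that point, carries the same value of $v$, and has $\partial_yv<0$. Thus $G\subset O$.

\smallskip
\emph{Step 4. Conclusion.}

Since $\partial_yv>0$ on $\{y=0\}$, one component of $\mathcal R$ contains a neighbourhood of the boundary. It does not meet $O$, for otherwise Step 1 would give $v(x',2\lambda)=v(x',0)=0$. This proves the statements on $\mathcal R_+$. It also follows that $\nabla v=0$ on $\partial O$.

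Let $x\in O$, and let $t\in(\uv(x),v(x))$ be a regular value of $v(x',\cdot)$. At the first $s>y$ with $v(x',s)=t$ we have $\partial_yv<0$. By Step 1 the component of $(x',s)$ has bounded height, so there is a first $\bar s>s$ with $\nabla v(x',\bar s)=0$. By Step 2, $v(x',\bar s)\le t$. Hence, for small $\xi\in\R^N$,
\[
\uv(x+\xi)\le v((x',\bar s)+\xi)\le t+C|\xi|^{1+\alpha},
\]
with $C$ independent of $t$. Letting $t\downarrow\uv(x)$, we see that $\nabla\uv=0$ almost everywhere in $O$. Outside $O$ we have $\nabla\uv=\nabla v$ almost everywhere. So $\nabla\uv=\chi_{\mathcal R_+}\nabla v$. This field has finite $C^{0,\alpha}$ norm, because $\nabla v=0$ on $\partial O$.
\end{proof}

The next lemma removes any restriction on the dimension. It uses rotations about distant axes to show that the level sets of $\uv$ cannot be too steep.

\begin{lemma}\label{limit}
Under the assumptions of Lemma \ref{structure}, $\lim_{y\to\infty}\uv(x',y)$ does not depend on $x'$.
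\end{lemma}

\begin{proof}
For $R>0$, let $\mathcal U=\mathcal R_+\cap\{\partial_1v>0\}\cap\{|x'|<R\}$. In $\mathcal U$ define
\[
\tau=\frac{\partial_yv}{\partial_1v}>0,\qquad\ell_j=y+(jR-x_1)\tau\quad(j=2,3).
\]
Let also $W=|\nabla v|^{\frac{p-2}2}\partial_1v$, which is bounded and continuous in $\RN$. The field $ye_1+(jR-x_1)e_N$ is a Killing field. By Lemma \ref{regular}(ii),
\begin{equation}\label{ell}
\dv\big((\partial_1v)^2A(\nabla v)\nabla\ell_j\big)=0\qquad\text{in }\mathcal U,
\end{equation}
and the eigenvalues of the matrix in \eqref{ell} are comparable to $W^2$. We have
\begin{equation}\label{ellb}
y+R\tau\le\ell_2\le y+3R\tau,\qquad\ell_2\le\ell_3\le2\ell_2 .
\end{equation}
Differentiating the identity $y=\ell_2-(2-x_1/R)(\ell_3-\ell_2)$ with respect to $y$, we get
\begin{equation}\label{one}
1\le4|\nabla\ell_2|+3|\nabla\ell_3| .
\end{equation}

Let $b>0$, $\eta\in C_c^\infty(B_R')$ and $\chi_\delta=\min\{1,(W/\delta-1)^+\}$. In $\mathcal U\cap\{\ell_j<b\}$ we have $y<b$ and $R\,\partial_yv<b\,\partial_1v$. Since $\partial_1v=0<\partial_yv$ on $\{y=0\}$, the closure $\mathcal K$ of this set is a compact subset of $\RN$. As $\mathcal R_+$ is closed in $\mathcal R$, the function $(b-\ell_j)^+\eta^2\chi_\delta^2$ has compact support in $\mathcal U$. Using it in \eqref{ell} gives
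\[
\int_{\mathcal U\cap\{\ell_j<b\}}W^2|\nabla\ell_j|^2\eta^2\chi_\delta^2\le Cb^2\int_{\mathcal U\cap\{\ell_j<b\}}W^2|\nabla(\eta\chi_\delta)|^2 .
\]
By Theorem \ref{reg}(ii),
\[
\int_{\mathcal K}W^2|\nabla\chi_\delta|^2\le4\int_{\mathcal K\cap\{\delta<W<2\delta\}}|\nabla W|^2\longrightarrow0\qquad\text{as }\delta\to0,
\]
so $\chi_\delta$ can be removed. Set
\[
I(r,b)=\int_{\mathcal U\cap\{|x'|<r,\ \ell_2<b\}}W^2 .
\]
We use the inequality for $\ell_2$ at level $b$ and for $\ell_3$ at level $2b$. With \eqref{ellb} and \eqref{one}, it yields
\[
I(r,b)\le\frac{Cb^2}{(r'-r)^2}\,I(r',2b)\qquad\text{for }r<r'\le R .
\]
Also $I(R,b)\le CR^{N-1}b$. Iterating $2N$ times, we obtain $I(R/2,b)\le C(b/R)^{4N}R^{N-1}b$. With the choice $R=b^{3/2}$, this tends to zero as $b\to\infty$.

Fix $r,\eps>0$, let $b$ be large, and consider a point of $B'_r\times(0,b/2)$ where $\partial_1\uv>0$. It belongs to $\mathcal U$. If $\ell_2\ge b$ there, then $\partial_1\uv\le6\sqrt b\,\partial_y\uv$ by \eqref{ellb}. If $\ell_2<b$, we use $\partial_1\uv\le\eps+C_\eps W^2$, which holds since $\nabla v$ is bounded. Therefore
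\[
\frac2b\int_{B'_r\times(0,b/2)}(\partial_1\uv)^+\le|B'_r|\Big(\frac{12\sup v}{\sqrt b}+\eps\Big)+\frac{2C_\eps}b\,I(R/2,b),
\]
and the left-hand side tends to zero as $b\to\infty$. The averages $\frac2b\int_0^{b/2}\uv\,dy$ converge to $\lim_{y\to\infty}\uv$, so this limit is nonincreasing in $x_1$. The same holds in every horizontal direction.
\end{proof}

\begin{proposition}\label{zero}
If $v$ is a bounded solution of \eqref{P} and $\D_\lambda[v]=0$ for all $\lambda>0$, then $v$ satisfies \eqref{star} for some $c>0$.
\end{proposition}

\begin{proof}
Let $m>0$ be the limit in Lemma \ref{limit}, and let $c=\max_{[0,m]}F$. By Lemma \ref{structure} we may apply Lemma \ref{upper} to $\uv$. So $\uv\le U_{c'}$ for all $c'>c$. Since $\partial_y\uv>0$ on $\{y=0\}$, we have $c>0$.

The convergence $\uv\to m$ is monotone, hence locally uniform in $x'$. So $\{v>t\}$ contains arbitrarily large balls for $t<m$. Lemma \ref{lower} gives $v\ge U_c$, and then $\uv\ge U_c$. By \eqref{down}, $\uv=U_c$ in $\Sigma_{y_c}$. This strip is therefore contained in $\mathcal R_+$, where $v=\uv$.
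\end{proof}

To use Proposition \ref{zero} in a compactness argument, we must deal with translates that tend to zero. For $f_0=0$ the following proof is that of \cite[Lemma 3.4]{FMS}.

\begin{lemma}\label{amplitude}
Let $u$ be a bounded solution of \eqref{P}, and let $u(x_n',1)\to0$. Then, for each compact set $\mathcal K\subset\overline{\RN}$, we have $\partial_yu>0$ in $(x_n',0)+\mathcal K$ for large $n$.
\end{lemma}

\begin{proof}
By Lemma \ref{lower}(ii) we have $f_0\le0$, so $|f(u)|\le Ku^{p-1}$. Let $\mathcal W$ be the set of positive solutions of $-\Delta_pw=f_0w^{p-1}$ in $\RN$ with $w=0$ on $\{y=0\}$ and $w(0,1)=1$. By Theorem \ref{small}(i), $\mathcal W$ is compact, and every subsequence of $u(x'+x_n',y)/u(x_n',1)$ has a limit point in $\mathcal W$ for the topology of $C^1_{loc}(\overline{\RN})$. It suffices to show that $\partial_yw>0$ in $\overline{\RN}$ for all $w\in\mathcal W$. If $f_0=0$, this follows from Theorem \ref{small}(ii).

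Let $f_0<0$, so that $p\ge2$. Fix $\lambda>0$ and let
\[
\Theta=\max\Big\{\frac{w(0,y)}{w(0,2\lambda-y)}:w\in\mathcal W,\ 0\le y\le\lambda\Big\}.
\]
Up to normalization $\mathcal W$ is invariant under horizontal translations, so $w\le\Theta w_\lambda$ in $\Sigma_\lambda$ for all $w\in\mathcal W$. If $\Theta>1$, the maximum is attained with $0<y<\lambda$. Theorem \ref{small}(iii) then gives $w\equiv\Theta w_\lambda$, which is false on $\{y=0\}$. Thus $w\le w_\lambda$ in $\Sigma_\lambda$ for every $\lambda$, and $\partial_yw\ge0$. The strict inequality follows from Theorems \ref{small}(iii) and \ref{hopf}.
\end{proof}

We can now carry out the counting argument.

\begin{proposition}\label{bounded}
Every bounded solution $u$ of \eqref{P} satisfies alternative {\rm(a)} or {\rm(b)} of Theorem \ref{main}.
\end{proposition}

\begin{proof}
Assume that (b) fails.

\smallskip
\emph{Step 1. Let $v>0$ be a limit of horizontal translates of $u$, with $\D_\lambda[v]=0$ for all $\lambda$. Then $v$ satisfies {\rm(a)}.}

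By Proposition \ref{zero}, $v$ satisfies \eqref{star}. If $y_c<\infty$, then $z=t_c$ is a flat level and $v\ge z$ in a half-space. So $\{u>t\}$ contains arbitrarily large balls for every $t<z$. By Lemma \ref{lower}, $u\ge U_{F(z)}$, contrary to our assumption.

\smallskip
For $k\in\mathbb Z^{N-1}$ let $Q_k=k+[0,1]^{N-1}$. Call $k$ \emph{$\Lambda$-bad} if $\partial_yu\le0$ at some point of $Q_k\times[0,\Lambda]$. Let $(\lambda_j)$ be an enumeration of the positive rationals.

\smallskip
\emph{Step 2. For every $\Lambda>0$ there is an integer $n$ such that}
\begin{equation}\label{gap}
\sum_{j\le n}\D_{\lambda_j}[u]\big(B'_n(k)\times(0,\lambda_j)\big)\ge\frac1n\qquad\text{\emph{for every $\Lambda$-bad $k$.}}
\end{equation}

Otherwise, for each $n$ there is a $\Lambda$-bad $k_n$ violating \eqref{gap}. By Lemma \ref{amplitude}, $u(k_n,1)$ does not tend to zero. So a subsequence of $u(x'+k_n,y)$ converges in $C^1_{loc}(\overline{\RN})$ to a nontrivial, hence positive, solution $v$. By Lemma \ref{envelope}(iii), $\D_\lambda[v]=0$ for rational $\lambda$, and then for all $\lambda$. By Step 1, $\partial_yv>0$ in $Q_0\times[0,\Lambda]$. This contradicts the fact that all $k_n$ are $\Lambda$-bad.

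\smallskip
\emph{Step 3. There are no bad points.}

Let $\mathcal N_\Lambda(R)$ be the number of $\Lambda$-bad $k$ with $|k|\le R$. Take $n$ from Step 2 and set $\Lambda'=2\max_{j\le n}\lambda_j$. For $R\ge n+N$, choose $0\le\eta\in C^\infty_c(B'_{3R})$ with $\eta=1$ in $B'_{2R}$ and $|\nabla\eta|\le2/R$. The balls $B'_n(k)$ have bounded overlap. For $j\le n$, the set $E$ of Lemma \ref{envelope}(ii) is covered by the cubes $Q_k$ with $k$ $\Lambda'$-bad. Summing \eqref{gap} and using \eqref{flux}, we find
\[
\mathcal N_\Lambda(R)\le C\sum_{j\le n}\int\eta\,d\D_{\lambda_j}[u]\le\frac CR\,\mathcal N_{\Lambda'}(4R),
\]
where $C$ and $\Lambda'$ do not depend on $R$. Apply this estimate $N$ times, with $\Lambda,\Lambda',\Lambda'',\dots$, and bound the last term by the total number of lattice points. For large $R$ we obtain
\[
\mathcal N_\Lambda(R)\le CR^{-N}R^{N-1}.
\]
Since $\mathcal N_\Lambda$ is nondecreasing, it vanishes identically.

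Thus $\partial_yu>0$ everywhere. By \eqref{flux}, $\D_\lambda[u]=0$ for all $\lambda$, and Step 1 applies to $v=u$.
\end{proof}

It remains to treat unbounded solutions. Here the Lipschitz bound provides large balls on which $u$ is large, and barriers are enough.

\begin{proposition}\label{unbounded}
Every unbounded solution $u$ of \eqref{P} with $|\nabla u|\le L$ satisfies \eqref{star} for some $c>0$.
\end{proposition}

\begin{proof}
Lemma \ref{lower} applies with $m=\infty$. Comparing slopes on $\{y=0\}$, we get $c_*:=\sup F\le L^p/p'$. By Lemma \ref{Fbound}, $F$ is also bounded below. Since $U_{c'}\ge Ly$ for large $c'$, we may define
\[
c=\inf\{c'>c_*:u\le U_{c'}\}.
\]
Then $u\le U_{c'}$ for all $c'>c$, and $c>0$ by Hopf's lemma. If $c=c_*$, then \eqref{star} follows from Lemma \ref{lower} and \eqref{down}.

Suppose that $c>c_*$. Then $g=[p'(c-F)]^{1/p}$ lies between two positive constants, and $y_c=\infty$. The function
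\[
d(x)=y-H_c(u(x))
\]
is nonnegative and Lipschitz continuous, and it vanishes on $\{y=0\}$. We shall prove that $d\equiv0$. Put
\[
\sigma(t)=\frac1{p-1}\int_0^tg^{-p-1},\qquad\mathcal L_t=g(t)^{p-1}\Delta'+\sigma'(t)\,\partial_N^2 .
\]
The maps $H_c$ and $\sigma$ are bi-Lipschitz, and the operators $\mathcal L_t$ are elliptic uniformly in $t\ge0$. For $x_0'\in\R^{N-1}$ and $\rho>0$ let
\[
Z(x)=\rho^{-1}\big(x'-x_0',\,\sigma(u(x))\big),\qquad x\in\overline{\RN}.
\]

\smallskip
\emph{Step 1. Let $D\subset\RN$ be bounded and open, and let $\psi\in C_c^\infty(\R^N)$ satisfy $\inf_t\inf_D\mathcal L_t\psi>0$. There are $\eps_0,C_0>0$, independent of $x_0'$ and $\rho$, with the following property. For $0<|\eps|\le\eps_0$ there is a continuous function $e$ on $Z^{-1}(\overline D)$, with $|e|\le C_0|\eps|Z_N$, such that
\[
\Gamma=\frac d{\eps\rho}-\psi(Z)-e
\]
has no local minimum in $Z^{-1}(D)$.}

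Replacing $u$ by $u(x_0'+\rho x',\rho y)/\rho$ changes $F$ into $F(\rho\,\cdot)$. So we may take $\rho=1$ and $x_0'=0$, provided that our constants depend on $F$ only through the bounds on $g$. Choose $T$, in terms of these bounds, with $\sigma(T)>\sup_DZ_N$. In $\R^{N-1}\times[0,T]$ consider the Cauchy problem
\begin{equation}\label{HJ}
h_t=\frac{\sqrt{1+|\nabla'h|^2}}{\big[p'\big(c-F(t)-\eps\,\partial_N\psi(x',\sigma(t))\big)\big]^{1/p}},\qquad h(x',0)=\eps\psi(x',0).
\end{equation}
The Hamiltonian is $C^1$ in $t$ and smooth in $(x',\nabla'h,\eps)$. Its derivatives in the latter variables are uniformly bounded for $|\nabla'h|\le1$ and small $\eps$. For $\eps=0$ the solution is $H_c(t)$, and the characteristics are the lines $x'=\text{const}$. For small $\eps$ the characteristic flow is thus close to the identity in $C^1$. The method of characteristics gives a $C^2$ solution, whose derivatives in $(x',\eps)$ of any fixed order are uniformly bounded. Differentiating \eqref{HJ} at $\eps=0$, we find
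\[
h=H_c(t)+\eps\psi(x',\sigma(t))+\omega(x',t),\qquad|\omega|\le C\eps^2t,\quad|D_{x'}\omega|+|D^2_{x'}\omega|\le C\eps^2 .
\]
Define $v$ by $v(x',h(x',t))=t$. By \eqref{HJ}, $|\nabla v|^p/p'=c-F(t)-\eps\,\partial_N\psi(x',\sigma(t))$. So \eqref{hodo} gives
\[
-\Delta_pv-f(v)=\eps\,(\mathcal L_t\psi)(x',\sigma(t))+O(\eps^2).
\]
Where $(x',\sigma(t))\in D$, the function $v$ is therefore a strict supersolution for small $\eps>0$, and a strict subsolution for small $\eps<0$.

Set $e=\omega(x',u)/\eps$, so that $\Gamma=(y-h(x',u))/\eps$. At a local minimum of $\Gamma$, a vertical translate of $v$ touches $u$, from above if $\eps>0$ and from below if $\eps<0$. The contact point is regular, so both functions are $C^2$ there. This contradicts the strict inequality.

\smallskip
\emph{Step 2. We have $\liminf_{\rho\to\infty}\rho^{-1}\sup_{|x|\le\rho}d=0$.}

Otherwise there are $\mu>0$, $\rho_n\to\infty$ and points $x_n$ with $|x_n|\le\rho_n$ and $d(x_n)\ge\mu\rho_n$. Since $y_n\ge d(x_n)$, we may assume that
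\[
\rho_n^{-1}\big(x_n',\sigma(U_c(y_n))\big)\longrightarrow P\in\RN .
\]
Fix $x_0'$, and take $\rho=\rho_n$ with $n$ large. If $|Z(x)-P|\le r$ and $d(x)<r\rho$, then $|x-x_n|\le Cr\rho$, and so $d(x)\ge(\mu-Cr)\rho$. Hence there is a small $r>0$, independent of $x_0'$, such that for large $n$
\begin{equation}\label{goodball}
d\ge r\rho\qquad\text{where }|Z-P|\le r .
\end{equation}

Let $q(Z)=|Z'-Z_NP'/P_N|^2+(Z_N-P_N)^2$. The ellipsoid $\{q<P_N^2\}$ has centre $P$ and is tangent to $\{Z_N=0\}$ at the origin. We may assume that it contains $\overline{B_r(P)}$. Take
\[
D=\{q<P_N^2\}\setminus\overline{B_r(P)},\qquad\psi=\exp(-Kq)-\exp(-KP_N^2)-\theta Z_N\quad\text{in }\overline D .
\]
We choose $K$ so large that Step 1 applies. Then we choose $\theta>0$ so small that $\psi(0,s)\ge2\theta s$ for small $s>0$. For such $s$ we have $(0,s)\in D$. Let $\eps=\min\{\eps_0,r,\theta/C_0\}$.

By $d\ge0$ and \eqref{goodball}, $\Gamma\ge0$ on $Z^{-1}(\partial D)$. Moreover $\Gamma\to+\infty$ as $|x|\to\infty$ in the closed set $Z^{-1}(\overline D)$. By Step 1, $\Gamma\ge0$ in this set. Evaluating at a fixed point $(x_0',y)$, with $n$ large, we get $d\ge\eps\theta\,\sigma(u)$ at that point. Since $\eps$ and $\theta$ do not depend on the point, the inequality holds in $\RN$. As $H_{c-\delta}(t)\le H_c(t)+C\delta t$ for small $\delta>0$, it follows that $u\le U_{c-\delta}$ for some $\delta\in(0,c-c_*)$. This contradicts the definition of $c$.

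\smallskip
\emph{Step 3. We have $d\equiv0$.}

Take $D=B_1'\times(0,1)$ and $\psi=-|Z'|^2+KZ_N^2-(K+1)Z_N$ in $\overline D$, with $K$ so large that Step 1 applies. Then $\psi\le0$ in $\overline D$, and $\psi\le-1$ on $\partial D\cap\{Z_N>0\}$. Let $C_1$ satisfy $H_c\le C_1\sigma$. Fix $x_0'$ and a small $\eps<0$, with $C_0|\eps|\le\frac12$. By Step 2 there are arbitrarily large $\rho$ such that $d\le|\eps|\rho/2$ in the compact set
\[
\mathcal K=Z^{-1}(\overline D)\cap\{y\le(C_1+1)\rho\}.
\]
For such $\rho$ we have $y=H_c(u)+d<(C_1+1)\rho$ in $\mathcal K$. By Step 1, the minimum of $\Gamma$ over $\mathcal K$ is attained at a point with $Z\in\partial D$. If $Z_N=0$ there, then $y=0$ and $\Gamma=-\psi\ge0$. If $Z_N>0$, then $\Gamma\ge-\frac12+1-\frac12=0$. So $\Gamma\ge0$ in $\mathcal K$.

A fixed point $(x_0',y)$ lies in $\mathcal K$ for large $\rho$, and there we obtain $d\le(K+2)|\eps|\,\sigma(u)$. Letting $\eps\to0$ gives $d=0$.
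\end{proof}

All the ingredients are now in place.

\begin{proof}[Proof of Theorem \ref{main}]
The alternative follows from Proposition \ref{bounded} if $u$ is bounded. If $u$ is unbounded, it follows from Proposition \ref{unbounded} and the observation after \eqref{star}.

Suppose that there is no flat level in $(0,\sup u)$. If (b) holds, then $z=\sup u$. Let $c=F(z)$. Lemma \ref{upper} and \eqref{down} give $u=U_c$ in $\Sigma_{y_c}$, and $u=z$ for $y\ge y_c$. So $u=U_c$ and $f(\sup u)=0$. If (a) holds and $u$ is bounded, then $\sup u=t_c$ and $y_c=\infty$. We have $f(t_c)\ge0$, and $f(t_c)>0$ would make $y_c$ finite. So $f(\sup u)=0$ again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
At a zero $z>0$ of $f$ we have $F(z)-F(t)\le C(z-t)^p$ for $t<z$ close to $z$. So \eqref{flat} cannot hold, and alternative (b) is excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
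If \eqref{record} holds, then $U_{F(z)}$ is a bounded solution. If $F$ is bounded and $c>\sup F$, then $U_c$ is a solution with bounded gradient.

Conversely, let $u$ be a solution with $|\nabla u|\le L$. In case (b) the flat level satisfies \eqref{record}. In case (a), either $u$ is bounded and $z=t_c$ satisfies \eqref{record}, or $t_c=\infty$ and $0<p'(c-F)\le L^p$ in $[0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) We place a bump on the flat core, as in the classical examples in balls (see \cite{Br}). Let $k=\frac p{p-2}$ and $\beta(x)=\big((1-|x|^{p'})^+\big)^k$. A direct computation gives $-\Delta_p\beta=\tilde f(\beta)$ in $\R^N$, where
\[
\tilde f(t)=(kp')^{p-1}\,t\,\big((N+2k)t^{1/k}-2k\big)
\]
is locally Lipschitz in $[0,\infty)$. Redefine $f(z+t)=\tilde f(t)$ for $t\ge0$, and let $c=F(z)$. Then $U_c(y)+\beta(x',y-y_c-2)$ is the required solution.

(ii) Let $u$ be a bounded solution, and let $z<\sup u$ be a flat level. Since $z$ is a simple zero, $f'(z)<0$. By Lemma \ref{Fbound}, $F(\sup u)\ge F(z)$. So there is a first $t_1>z$ with $F(t_1)=F(z)$. As the zeros of $f$ are simple,
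\[
F(z)-F(t)\ge C^{-1}(t-z)^2(t_1-t)^2\qquad\text{in }[z,t_1].
\]
Because $p>2$, the equation $\frac1{p'}(\phi')^p=F(z)-F(\phi)$ has an increasing solution that goes from $z$ to $t_1$ on a bounded interval, with zero slope at both ends. Join, in this order, the increasing part of $U_{F(z)}$, the function $\phi$, its mirror image, and the constant $z$. The result is a bounded one-dimensional solution which is not monotone. The last assertion follows from Theorem \ref{main}.
\end{proof}

\end{document}
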